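\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\gap}{\mathrm{gap}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}

\setlist[enumerate,1]{label={\rm(\roman*)}, ref={\rm\roman*}}

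\title[Invariants of polynomial automorphisms]{On the finite generation of invariants of polynomial automorphisms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hilbert's fourteenth problem has a negative answer for cyclic groups of polynomial automorphisms over every field of positive characteristic, finite fields included. For each prime $p$, we write down a tame automorphism of the polynomial ring in five variables over $\F_p$ whose ring of invariants is not Noetherian. The example rests on an explicit valuation at infinity of the affine plane over $\F_p$, which also yields a valuation semigroup on $\PP^2$ that is not finitely generated.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{intro}

Whether the polynomials fixed by a group form a finitely generated algebra is among the oldest questions of invariant theory. It goes back to Hilbert's fourteenth problem, and Nagata \cite{Nag59} showed that the answer is negative in general. Much of the later work has aimed at counterexamples with a small group, few variables, or a small ground field; \textit{cf.}~\cite{Rob90,DF99,Tot08}. Finite fields are the most delicate case, since the classical constructions depend on elements of infinite order in an algebraic group, and over a finite field there are none. In this article, we make all three restrictions at once: the group is generated by a \emph{single} polynomial automorphism, there are five variables, and the field may be as small as $\F_p$.

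A common way of producing such counterexamples is to identify the ring of invariants with the Rees algebra of a filtration and then to study the filtration. This is the method of Roberts \cite{Rob90}, whose example was interpreted in terms of group actions by A'Campo-Neuen \cite{AC94}. Over finite fields, the first examples of the required geometric behavior are due to Totaro. He found linear actions of algebraic groups with non-finitely generated invariants in \cite{Tot08}, and curves of self-intersection zero of which no multiple moves in \cite{Tot09}. Sannai--Tanaka \cite{ST19} used the latter to obtain non-Noetherian symbolic Rees algebras.

\subsection{Invariants of a single automorphism}
\label{introcyclic}

Let $k$ be a field and $\sigma$ a $k$-automorphism of $B=k[z_1,\ldots,z_n]$. We are interested in the algebra
$$B^\sigma=\{F\in B\mid \sigma(F)=F\}.$$
It is finitely generated if $\sigma$ has finite order, by Noether's theorem, and if $n\le 3$, by a theorem of Zariski; see Section~\ref{varying}.

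In characteristic zero, the invariants of the exponential of a locally nilpotent derivation are the kernel of that derivation. The derivation of Daigle--Freudenburg \cite{DF99} therefore provides an automorphism in five variables for which $B^\sigma$ is not finitely generated.

This route is closed in characteristic $p>0$. Every non-trivial element of the additive group has order $p$, so it cannot give a counterexample, whatever the action. Moreover, the characteristic $p$ versions of the actions of Roberts and Daigle--Freudenburg have finitely generated invariants, as was shown by Kurano \cite{Kur93} and Dufresne--Maurischat \cite{DM10}. The linear examples of \cite{Tot08} do not help either, because every linear automorphism over a finite field has finite order. To our knowledge, no automorphism with non-finitely generated invariants was known in positive characteristic, in any number of variables.

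\subsection{Results}
\label{introresults}

Our main result settles this question.

\begin{introthm}[Theorem~\ref{thmmain}]
Let $p$ be a prime. There is a tame automorphism $\sigma$ of the polynomial ring in five variables over $\F_p$ such that, for every field $k$ of characteristic $p$, the ring $k[z_1,\ldots,z_5]^\sigma$ is not Noetherian. In particular, it is not finitely generated.
\end{introthm}

Thus, the number of variables is the same as in \cite{DF99}. We do not decide the remaining case $n=4$.

The proof has two parts. The first one takes place in the affine plane. For suitable coprime integers $a,b$ with $b=ai+1$, we perturb the cusp $y^a=x^b$ by the Laurent monomial $y/x^i$, whose weight is a gap of the numerical semigroup generated by $a$ and $b$. Measuring the growth of polynomials along the level curves of $y^a-x^b+y/x^i$ leads to a degree function $\delta$, that is, to the negative of a valuation centered at infinity.

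\begin{introthm}[Theorem~\ref{thmdelta}]
Every non-constant $F\in k[x,y]$ satisfies $\delta(F)>0$, but the polynomials with $\delta(F)\le ab$ form an infinite-dimensional vector space.
\end{introthm}

Over the real numbers, degree functions with these two properties were found by Mondal--Netzer \cite{MN14}, also by means of Laurent polynomials. In characteristic $p$, one has to make sure that the gap does not disappear when $p$-th powers are taken (\textit{cf.}~Remark~\ref{remfail}). The idea of following a single obstruction through all powers of Frobenius is Totaro's \cite[Theorem~5.1]{Tot09}. In our situation, it comes down to a statement about digits in base $p$, which we prove directly.

In the second part, we realize the filtration by $\delta$ inside a ring of invariants. The role of the additive group is taken over by a matrix in $\mathrm{SL}_2(\F_p[t])$ that has infinite order but is congruent to the identity modulo a high power of $t$. Because of this congruence, the matrix still acts by a polynomial automorphism after a change of coordinates with poles along $t=0$. Both parts are elementary, and we carry the case $p=2$ along as a running example.

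\section{Notation and preliminaries}
\label{prelim}

Throughout, $k$ is an arbitrary field of characteristic $p>0$, unless we say otherwise, and $\N$ contains $0$. We write $\lfloor r\rfloor$ and $\{r\}$ for the integral and the fractional part of a real number $r$. An automorphism of a polynomial ring is \emph{elementary} if it adds to one variable a polynomial in the others and fixes the others. It is \emph{tame} if it is a product of elementary and linear automorphisms.

\subsection{Degree functions and Rees algebras}
\label{rees}

A \emph{degree function} on a $k$-domain $R$ is a map $\delta\colon R\to\Z\cup\{-\infty\}$ such that $-\delta$ is the restriction of a valuation of $\Frac(R)$ that is trivial on $k$. Its \emph{Rees algebra} is
$$\CR(\delta):=\bigoplus_{m\in\Z}\{F\in R\mid\delta(F)\le m\}\cdot t^m\ \subseteq\ R[t^{\pm1}].$$

\begin{lemma}
\label{lemrees}
Assume that $\delta(F)>0$ for all $F\in R\setminus k$ and that the space $\{F\in R\mid \delta(F)\le m\}$ has infinite dimension for some $m$. Then $\CR(\delta)$ is not Noetherian.
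\end{lemma}

\begin{proof}
By the first assumption, $\CR(\delta)$ is $\N$-graded with degree zero part $k$. Hence, the ideal generated by a subspace $V$ of the degree $m$ part meets this part exactly in $V$. An infinite strictly increasing chain of such subspaces gives an infinite strictly increasing chain of ideals.
\end{proof}

\subsection{Numerical setup}
\label{setup}

We fix the integers
\begin{equation}
\label{eqab}
a:=p+1,\qquad b:=1+p^2+p^4+\cdots+p^{2p+2},\qquad c:=ab=\frac{p^{2p+4}-1}{p-1}.
\end{equation}
The sum defining $b$ has $p+2$ terms, each congruent to $1$ modulo $a$. Therefore,
$$b=ai+1$$
for some integer $i>0$, and $a,b$ are coprime. We will use repeatedly that
\begin{equation}
\label{eqcong}
a\equiv b\equiv c\equiv1\pmod p.
\end{equation}
Let $\Gamma:=\N a+\N b$. A \emph{gap} is a positive integer that does not lie in $\Gamma$. All gaps are smaller than $c$.

\subsection{Decomposing the Laurent ring}
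\label{decomp}

We grade $A:=k[x^{\pm1},y]$ by giving $x$ weight $a$ and $y$ weight $b$. For $0\ne F\in A$, let $\wt(F)$ be the largest weight occurring in $F$ and $\ini(F)$ the homogeneous component of this weight.

Every $w\in\Z$ is the weight of exactly one monomial
$$m_w=x^jy^l\quad\text{with } j\in\Z \text{ and } 0\le l<a,$$
and we have $j\ge0$ if and only if $w\in\Gamma$. Set
$$f:=y^a-x^b,\qquad \mu:=m_1=y/x^i,\qquad g:=f+\mu.$$
Then $f$ is homogeneous of weight $c$, and $\ini(g)=f$.

Both $f$ and $g$ are monic of degree $a$ in $y$ over $k[x^{\pm1}]$. By repeated division with remainder, each of the families
$$(m_wf^n)_{w\in\Z,\,n\in\N}\qquad\text{and}\qquad(m_wg^n)_{w\in\Z,\,n\in\N}$$
is a $k$-basis of $A$. In the same way, the $m_wf^n$ with $w\in\Gamma$ form a basis of $k[x,y]$. We obtain a decomposition into graded free $k[f]$-modules
\begin{equation}
\label{eqdecomp}
A=k[x,y]\oplus A_{\gap}\oplus A_-,
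\end{equation}
where $A_{\gap}$ is generated by the $m_w$ with $w$ a gap and $A_-$ by the $m_w$ with $w<0$.

\begin{lemma}
\label{leminitial}
Let $F=\sum\gamma_{w,n}m_wg^n$ be a non-zero element of $A$, and let $W$ be the maximum of $w+nc$ over all pairs with $\gamma_{w,n}\neq0$. Then
$$\wt(F)=W\quad\text{and}\quad \ini(F)=\sum_{w+nc=W}\gamma_{w,n}m_wf^n .$$
\end{lemma}

\begin{proof}
We have $\ini(m_wg^n)=m_wf^n$, which has weight $w+nc$. These elements are linearly independent, so no cancellation occurs in weight $W$.
\end{proof}

\begin{example}
\label{ex1}
For $p=2$, we get $a=3$, $b=85$, $c=255$, and $i=28$; hence,
$$g=y^3+x^{85}+y/x^{28}.$$
The monomial $y/x^{28}$ has weight $1$, the smallest gap of $\Gamma=3\N+85\N$.
\end{example}

\section{The valuation associated with a gap}
\label{valuation}

In this section, we construct the degree function $\delta$ and examine the filtration that it induces on $k[x,y]$. The main result is Theorem~\ref{thmdelta}.

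\begin{definition}
\label{dfndelta}
For $0\neq F=\sum\gamma_{w,n}m_wg^n\in A$, we set
\begin{align*}
\delta(F)&:=\max\{w\mid\gamma_{w,n}\neq0\text{ for some }n\},\\
\ell_F(\xi)&:=\textstyle\sum_n\gamma_{\delta(F),n}\,\xi^n\ \in\ k[\xi]\setminus\{0\}.
\end{align*}
Moreover, $\delta(0):=-\infty$.
\end{definition}

For instance, $\delta(x)=a$, $\delta(y)=b$, $\delta(g)=0$, and $\delta(f)=1$. This is an instance of MacLane's construction of valuations from key polynomials \cite{Mac36}.

\subsection{An alternative view on $\delta$}
\label{alternative}

We can also compute $\delta$ as a pole order along a parametrized branch. If $\CO$ is a discrete valuation ring with uniformizer $s$, then $O(s^r)$ stands for an unspecified element of $s^r\CO$.

\begin{lemma}
\label{lembranch}
Let $\CO$ be a discrete valuation ring containing $k$, with uniformizer $s$. Let $\alpha,\beta\in\CO$, and let $\tilde x,\tilde y\in\Frac(\CO)$ be of the form
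\begin{align*}
\tilde x&=s^{-a}\left(1+\alpha s^c+O(s^{c+1})\right),\\
\tilde y&=s^{-b}\left(1-s^{c-1}+\beta s^c+O(s^{c+1})\right).
\end{align*}
Then, for every $0\neq F\in A$,
$$F(\tilde x,\tilde y)=s^{-\delta(F)}\left(\ell_F(\beta-\alpha)+O(s)\right).$$
\end{lemma}

\begin{proof}
Using \eqref{eqcong} and $2(c-1)\ge c+1$, we find
$$\tilde y^{\,a}=s^{-c}-s^{-1}+\beta+O(s)\quad\text{and}\quad \tilde x^{\,b}=s^{-c}+\alpha+O(s).$$
Furthermore, $m_w(\tilde x,\tilde y)=s^{-w}(1+O(s^{c-1}))$ for every $w$. In particular, we have $\mu(\tilde x,\tilde y)=s^{-1}+O(s)$, and therefore $g(\tilde x,\tilde y)=\beta-\alpha+O(s)$. It remains to insert this into the expansion of $F$.
\end{proof}

Let us apply the lemma to $\CO=k(\xi)[[s]]$ and
$$\tilde x=s^{-a},\qquad \tilde y=s^{-b}\left(1-s^{c-1}+\xi s^c\right).$$
We see that $\delta(F)$ is the pole order of $F(\tilde x,\tilde y)$ and that $\ell_F(\xi)$ is its leading coefficient. Consequently, $\delta$ is a degree function, and $\ell_{FG}=\ell_F\ell_G$.

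\subsection{Frobenius powers of the gap}
\label{frobenius}

The numbers \eqref{eqab} were chosen for the sake of the next two lemmas.

\begin{lemma}
\label{lemgap}
For every $q=p^e$ with $e\ge0$, the component of $\mu^q$ in $A_{\gap}$ with respect to \eqref{eqdecomp} is non-zero.
\end{lemma}

\begin{proof}
We have $1/a=(p-1)/(p^2-1)$ and $1/c=(p-1)/(p^{2p+4}-1)$. The relation $b=ai+1$ says that $i/b=1/a-1/c$. Thus,
$$\frac1a=\sum_{j\ge1}\frac{p-1}{p^{2j}}\qquad\text{and}\qquad
\frac ib=\sum_{\substack{j\ge1\\ (p+2)\nmid j}}\frac{p-1}{p^{2j}}.$$
These are the expansions in base $p$, and both have infinitely many zero digits. The second one arises from the first by replacing infinitely many non-zero digits with $0$, while infinitely many others are kept.

Now multiply by $q$, and set $r:=\lfloor q/a\rfloor$ and $n:=\lfloor iq/b\rfloor$. Comparing the digits behind the point gives
\begin{equation}
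\label{eqfrac}
0<\{iq/b\}<\{q/a\}.
\end{equation}
Comparing those in front of the point, we see that each digit of $n$ is either $0$ or equal to the corresponding digit of $r$. By Lucas' theorem,
\begin{equation}
\label{eqlucas}
\binom rn\equiv1\pmod p.
\end{equation}

Write $q=ra+l$, so that $l=a\{q/a\}<a$. Since $y^a=x^b+f$, the expansion of $\mu^q$ in the first of our two bases is
$$\mu^q=x^{-iq}y^l(x^b+f)^r=\sum_{j=0}^r\binom rj\,x^{bj-iq}y^l\,f^{r-j}.$$
Consider the summand with $j=n$, whose coefficient is non-zero by \eqref{eqlucas}. By \eqref{eqfrac}, the exponent $bn-iq=-b\{iq/b\}$ is negative, whereas the monomial $x^{bn-iq}y^l$ has the positive weight $c\,(\{q/a\}-\{iq/b\})$. This weight is therefore a gap.
\end{proof}

\begin{example}
\label{ex2}
Continuing Example~\ref{ex1}, we have
$$\mu^4=\frac{y\,(x^{85}+f)}{x^{112}}=\frac{y}{x^{27}}+\frac{y}{x^{112}}\,f=m_4+m_{-251}\,f,$$
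and $4$ is a gap. For $q=256$, the weight of $\mu^q$ exceeds all gaps. Nevertheless, we have $r=85$ and $n=84$, and the component of $\mu^{256}$ in $A_{\gap}$ is $\binom{85}{84}\mu f=\mu f$.
\end{example}

\begin{lemma}
\label{lemlead}
Let $\Phi\in k[T]$ be non-constant. Then $\Phi(g)\neq\Phi(f)$, and
$$\ini\left(\Phi(g)-\Phi(f)\right)=\gamma\,f^{n}\mu^q$$
for some $\gamma\in k^\times$, some $n\in\N$, and some power $q$ of $p$.
\end{lemma}

\begin{proof}
Write an integer $M\ge1$ as $M=qM'$, where $q$ is a power of $p$ and $p\nmid M'$. Then
$$g^M-f^M=(f^q+\mu^q)^{M'}-f^{qM'}=\sum_{j=1}^{M'}\binom{M'}{j}f^{M-jq}\mu^{jq}.$$
The $j$-th summand has weight $Mc-jq(c-1)$. Hence, $\ini(g^M-f^M)=M'f^{M-q}\mu^q$, and its weight is
$$W(M):=q\left(M'c-(c-1)\right).$$
By \eqref{eqcong}, the second factor is congruent to $M'$ modulo $p$. So $q$ is the exact power of $p$ dividing $W(M)$. It follows that $W(M)$ determines first $q$ and then $M'$; \textit{i.e.}, the function $W$ is injective.

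Now let $\Phi=\sum_M\varphi_MT^M$. The non-zero summands of
$$\Phi(g)-\Phi(f)=\sum_{M\ge1}\varphi_M\left(g^M-f^M\right)$$
have pairwise different weights. The one of largest weight provides the initial form of the sum.
\end{proof}

\subsection{Shape of the filtration}
\label{shapefiltration}

From now on, $\CR(\delta)$ denotes the Rees algebra of the restriction of $\delta$ to $k[x,y]$.

\begin{theorem}
\label{thmdelta}
The degree function $\delta$ has the following properties:
\begin{enumerate}
\item\label{d1} Every non-constant $F\in k[x,y]$ satisfies $\delta(F)>0$.
\item\label{d2} The space $\{F\in k[x,y]\mid\delta(F)\le c\}$ has infinite dimension.
\end{enumerate}
In particular, $\CR(\delta)$ is not Noetherian.
\end{theorem}

\begin{proof}
\eqref{d1} Let $F\in k[x,y]$ with $\delta(F)\le0$. By Definition~\ref{dfndelta}, we can write
$$F=\Phi(g)+Q,$$
where $\Phi\in k[T]$ and $Q$ is a linear combination of the $m_wg^n$ with $w<0$. Set $P:=F-\Phi(f)\in k[x,y]$. Then
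\begin{equation}
\label{eqPQ}
\Phi(g)-\Phi(f)=P-Q.
\end{equation}
If $P\ne0$, then $\ini(P)\in k[x,y]$. If $Q\neq0$, then $\ini(Q)\in A_-$ by Lemma~\ref{leminitial}. Since $k[x,y]\cap A_-=0$, these two initial forms cannot cancel. Thus, unless $P=Q=0$, the difference $P-Q$ is non-zero, and its initial form lies in $k[x,y]\oplus A_-$.

Suppose that $\Phi$ is not constant. By Lemma~\ref{lemlead}, the left-hand side of \eqref{eqPQ} is non-zero and has initial form $\gamma f^n\mu^q$. As \eqref{eqdecomp} is a decomposition into free $k[f]$-modules, Lemma~\ref{lemgap} shows that this form has a non-zero component in $A_{\gap}$. This is a contradiction. So $\Phi$ is constant, and \eqref{eqPQ} reads $P-Q=0$. As we have just seen, this forces $Q=0$, and $F$ is constant.

\eqref{d2} For $W\in\N$, let $V_W$ be the space of polynomials in $k[x,y]$ of weight at most $W$. It has a basis consisting of the $m_wf^n$ with $w\in\Gamma$ and $w+nc\le W$. By Lemma~\ref{leminitial}, the expansion $\sum\gamma_{w,n}m_wg^n$ of an element of $V_W$ involves only pairs with $w+nc\le W$. Hence, the inequality $\delta\le c$ is described on $V_W$ by the linear equations
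$$\gamma_{w,n}=0\qquad\text{for } w>c \text{ and } w+nc\le W.$$
Every $w>c$ lies in $\Gamma$, so each pair indexing an equation also indexes a basis element of $V_W$. The pairs $(0,n)$ with $nc\le W$ index basis elements but no equations. The space of solutions therefore has dimension greater than $W/c$, and $W$ was arbitrary.

The last claim follows from Lemma~\ref{lemrees}.
\end{proof}

\begin{remark}
\label{remfail}
Part \eqref{d1} does not hold for arbitrary exponents. Take $p=2$ and $(a,b)=(2,3)$, so that $f=y^2+x^3$ and $g=f+y/x$. The weight of $y/x$ is a gap, but $(y/x)^2=x+f/x^2$ has no component in $A_{\gap}$. Accordingly, the non-constant polynomial $f^2+x=g^2+f/x^2$ has degree $\delta=0$.
\end{remark}

Theorem~\ref{thmdelta} has an immediate consequence for valuation semigroups in the sense of \cite{KK12,LM09}. For $0\neq F\in k[x,y]$, set $\nu(F):=(\delta(F),\deg\ell_F)\in\Z^2$. This is the lexicographically largest pair $(w,n)$ occurring in the expansion of $F$. By Section~\ref{alternative}, the map $-\nu$ extends to a rank two valuation of the function field of $\PP^2$.

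\begin{corollary}
\label{corsemigroup}
The valuation semigroup
$$S:=\{(e,\nu(F))\mid 0\neq F\in k[x,y],\ \deg F\le e\}\subseteq\Z^3$$
of $(\PP^2,\CO(1))$ is not finitely generated.
\end{corollary}

\begin{proof}
It suffices to treat the image $S'$ of $S$ under the projection to the last two coordinates. By Theorem~\ref{thmdelta}\eqref{d1}, all non-zero elements of $S'$ have a positive first coordinate. If $S'$ were finitely generated, only finitely many of its elements would have first coordinate at most $c$. However, by Gaussian elimination, $\nu$ takes exactly $d$ values on the non-zero elements of a $d$-dimensional subspace of $k[x,y]$. This contradicts Theorem~\ref{thmdelta}\eqref{d2}.
\end{proof}

\section{Shape of the ring of invariants}
\label{invariants}

We now define the automorphism $\sigma$ and describe its invariants in terms of $\delta$; see Theorem~\ref{thmshape}. We work in the polynomial ring
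$$B:=k[t,u,v,w_1,w_2]$$
and use the abbreviations
$$N:=c+b,\qquad \tau:=t^N,\qquad s:=tv.$$

\subsection{A twist of infinite order}
\label{twist}

On the subring $k[t,u,v]$, we set
\begin{equation}
\label{eqsigma1}
\sigma(t):=t,\qquad \sigma(u):=u+t^{N+1}v,\qquad \sigma(v):=v+t^{N-1}\left(u+t^{N+1}v\right).
\end{equation}
This is a product of two elementary automorphisms. In terms of $u$ and $s$, it reads
\begin{equation}
\label{eqmatrix}
\begin{pmatrix}\sigma(u)\\ \sigma(s)\end{pmatrix}
=\begin{pmatrix}1&\tau\\ \tau&1+\tau^2\end{pmatrix}
\begin{pmatrix}u\\ s\end{pmatrix}.
\end{equation}

\begin{lemma}
\label{lemtwist}
Let $Y:=u^2+\tau us-s^2$. Then $k[t^{\pm1},u,s]^\sigma=k[t^{\pm1},Y]$.
\end{lemma}

\begin{proof}
Write $u'=\sigma(u)=u+\tau s$ and $s'=\sigma(s)=s+\tau u'$. Then
$$\sigma(Y)=u'^2-s'(s'-\tau u')=u'^2-s's=u'(u'-\tau s)-s^2=u'u-s^2=Y.$$

For the other inclusion, let $K$ be an algebraic closure of $k(t)$. The matrix in \eqref{eqmatrix} has determinant $1$ and trace $2+\tau^2$. Its eigenvalues $\lambda,\lambda^{-1}\in K$ are therefore transcendental over $k$; in particular, they are distinct and not roots of unity. Let $L_1,L_2\in K[u,s]$ be linear forms that are eigenvectors for these eigenvalues. The $K$-linear extension of $\sigma$ multiplies $L_1^{j}L_2^{l}$ by $\lambda^{j-l}$, so $K[u,s]^\sigma=K[L_1L_2]$. Being a non-zero invariant quadratic form, $Y$ is a scalar multiple of $L_1L_2$.

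It follows that every invariant in $k[t^{\pm1},u,s]$ has the form $\sum_e\gamma_eY^e$ with $\gamma_e\in K$. Since $\gamma_e$ is the coefficient of $u^{2e}$ in this polynomial, it belongs to $k[t^{\pm1}]$.
\end{proof}

\subsection{Changing coordinates}
\label{coordinates}

Consider the polynomials
$$h_1(s):=s^{b-a}\left(1+s^{c-1}\right)\qquad\text{and}\qquad h_2(s):=s^{b}\left(1+s^{c-1}\right).$$
By \eqref{eqmatrix}, we have $\sigma(s)\equiv s$ modulo $t^N$. Hence, $h_j(\sigma(s))-h_j(s)$ is divisible by $t^N$ in $k[t,u,v]$ for $j=1,2$, and the following definition makes sense.

\begin{definition}
\label{dfnsigma}
We extend \eqref{eqsigma1} to an endomorphism $\sigma$ of $B$ by
\begin{align*}
\sigma(w_1)&:=w_1-Y\cdot\frac{h_1(\sigma(s))-h_1(s)}{t^{N-a}},\\
\sigma(w_2)&:=w_2-Y\cdot\frac{h_2(\sigma(s))-h_2(s)}{t^{N}}.
\end{align*}
\end{definition}

Both $w_1$ and $w_2$ are shifted by elements of $k[t,u,v]$. Thus, $\sigma$ is a product of four elementary automorphisms, all of them defined over $\F_p$. By construction, it fixes the polynomials
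$$X:=Y\,h_1(s)+t^{N-a}w_1\qquad\text{and}\qquad Z:=Y\,h_2(s)+t^{N}w_2 .$$

\begin{lemma}
\label{lemintersection}
The elements $t,X,Y,Z$ are algebraically independent over $k$, and
$$B^\sigma=k[t^{\pm1},X,Y,Z]\cap B .$$
\end{lemma}

\begin{proof}
Once $t$ is inverted, we can solve for $v,w_1,w_2$ in terms of $t,u,s,X,Z$. So $B[t^{-1}]$ is the polynomial ring over $k[t^{\pm1},u,s]$ in the two $\sigma$-invariant variables $X$ and $Z$. Lemma~\ref{lemtwist} gives $B[t^{-1}]^\sigma=k[t^{\pm1},Y][X,Z]$, and both claims follow.
\end{proof}

\begin{example}
\label{ex3}
Continuing Example~\ref{ex2}, we have $N=340$ and
$$\sigma(u)=u+t^{341}v,\qquad\sigma(v)=v+t^{339}u+t^{680}v.$$
The three invariants constructed above are $Y=u^2+t^{341}uv+t^2v^2$ and
$$X=Y\left((tv)^{82}+(tv)^{336}\right)+t^{337}w_1,\qquad Z=Y\left((tv)^{85}+(tv)^{339}\right)+t^{340}w_2.$$
Further invariants arise by dividing out powers of $t$; for instance, $X/t^{82}$ and $Z/t^{85}$ lie in $B^\sigma$.
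\end{example}

\subsection{Orders of vanishing}
\label{orders}

It remains to decide which powers of $t$ can be divided out. Let $\ord_t$ be the valuation of $\Frac(B)$ with valuation ring $\CO:=B_{(t)}$. Its residue field is $k(u,v,w_1,w_2)$. The \emph{leading coefficient} of $H\neq0$ is the residue class of $t^{-\ord_t(H)}H$.

For $0\neq F\in k[x,y]$ and an integer $e\ge\deg F$, we denote by
$$F^{[e]}:=Z^e\,F(X/Z,\,Y/Z)\in k[X,Y,Z]$$
the homogenization of $F$ in degree $e$.

\begin{lemma}
\label{lemorder}
We have $\ord_t F^{[e]}=be-\delta(F)$, and the leading coefficient of $F^{[e]}$ is
$$u^{2e}\,v^{be-\delta(F)}\,\ell_F(\eta),\qquad\text{where }\eta:=-\frac{w_1}{u^2v^{N-a}} .$$
\end{lemma}

\begin{proof}
The elements $v$ and $Y$ are units of $\CO$, the latter with residue class $u^2$, and $s=tv$ is a uniformizer. Set $\theta_1:=w_1/(Yv^{N-a})$ and $\theta_2:=w_2/(Yv^{N})$. Since $N=c+b$, we have
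$$X=Ys^{b-a}\left(1+s^{c-1}+\theta_1s^c\right)\quad\text{and}\quad Z=Ys^{b}\left(1+s^{c-1}+\theta_2s^c\right).$$
Consequently,
\begin{align*}
X/Z&=s^{-a}\left(1+(\theta_1-\theta_2)s^c+O(s^{c+1})\right),\\
Y/Z&=s^{-b}\left(1-s^{c-1}-\theta_2s^c+O(s^{c+1})\right).
\end{align*}
Lemma~\ref{lembranch} applies with $\alpha=\theta_1-\theta_2$ and $\beta=-\theta_2$, and it yields
$$F^{[e]}=Y^e\,s^{be-\delta(F)}\left(\ell_F(-\theta_1)+O(s)\right).$$
The residue class of $-\theta_1$ is $\eta$. As $\eta$ is transcendental over $k$, we have $\ell_F(\eta)\neq0$.
\end{proof}

\begin{theorem}
\label{thmshape}
The ring of invariants $B^\sigma$ is spanned over $k$ by the elements
$$t^{m-be}\,F^{[e]}\qquad\text{with }\ 0\ne F\in k[x,y],\quad e\ge\deg F,\quad m\ge\delta(F).$$
\end{theorem}

\begin{proof}
By Lemma~\ref{lemintersection}, the ring $B^\sigma$ consists of those $H\in k[t^{\pm1},X,Y,Z]$ that satisfy $\ord_t(H)\ge0$. Sorting the terms of a non-zero $H\in k[t^{\pm1},X,Y,Z]$ by their degree in $X,Y,Z$ and by the power of $t$, we write
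$$H=\sum_{(e,m)}t^{m-be}\,F_{e,m}^{[e]},$$
where $(e,m)$ runs through a finite subset of $\N\times\Z$ and each $F_{e,m}\in k[x,y]$ is non-zero of degree at most $e$. By Lemma~\ref{lemorder}, the summand with index $(e,m)$ has order $m-\delta(F_{e,m})$.

Let $\rho$ be the smallest of these orders. A summand of order $\rho$ has leading coefficient
$$u^{2e}\,v^{be-m+\rho}\,\ell_{F_{e,m}}(\eta).$$
Different pairs $(e,m)$ lead to different monomials in $u$ and $v$, and $u,v,\eta$ are algebraically independent over $k$. Hence, these leading coefficients do not cancel, and $\ord_t(H)=\rho$. We conclude that $H\in B^\sigma$ if and only if $m\ge\delta(F_{e,m})$ for all pairs $(e,m)$ that occur.
\end{proof}

\section{Failure of finite generation}
\label{failure}

\subsection{Return to the Rees algebra}
\label{return}

Dehomogenizing the description in Theorem~\ref{thmshape} takes us back to Section~\ref{valuation}.

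\begin{theorem}
\label{thmmain}
Let $k$ be a field of characteristic $p>0$, and let $\sigma$ be the tame automorphism of $B=k[t,u,v,w_1,w_2]$ from Definition~\ref{dfnsigma}, which is defined over $\F_p$. Then $B^\sigma$ is not Noetherian. In particular, it is not a finitely generated $k$-algebra.
\end{theorem}

\begin{proof}
Since $t,X,Y,Z$ are algebraically independent, there is a homomorphism of $k[t^{\pm1}]$-algebras
$$\pi\colon k[t^{\pm1},X,Y,Z]\longrightarrow k[x,y][t^{\pm1}],\qquad (X,Y,Z)\longmapsto\left(t^bx,\,t^by,\,t^b\right).$$
It sends $t^{m-be}F^{[e]}$ to $F\cdot t^m$. By Theorem~\ref{thmshape}, we therefore have $\pi(B^\sigma)=\CR(\delta)$. This ring is not Noetherian by Theorem~\ref{thmdelta}, so neither is $B^\sigma$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lemtwist} applies to every power $\sigma^r$ with $r\neq0$. Hence, $B^{\sigma^r}=B^\sigma$, and finite generation is not restored by passing to an iterate.
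\end{remark}

\subsection{Varying $k$ and $n$}
\label{varying}

We finish by combining Theorem~\ref{thmmain} with two known results. Daigle--Freudenburg \cite{DF99} constructed, over every field of characteristic zero, a locally nilpotent derivation of the polynomial ring in five variables whose kernel is not finitely generated. Zariski's theorem states that $L\cap R$ is finitely generated whenever $R$ is a normal domain of finite type over a field $k$ and $L\subseteq\Frac(R)$ is a subfield containing $k$ of transcendence degree at most two; see \cite{Zar54} and \cite{Nag65}.

\begin{corollary}
\label{corall}
Let $k$ be a field of arbitrary characteristic, and let $R=k[z_1,\ldots,z_n]$.
\begin{enumerate}
\item\label{c1} If $n\le3$, then $R^\sigma$ is finitely generated for every $k$-automorphism $\sigma$ of $R$.
\item\label{c2} If $n\ge5$, then there is a $k$-automorphism $\sigma$ of $R$ such that $R^\sigma$ is not finitely generated.
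\end{enumerate}
\end{corollary}

\begin{proof}
\eqref{c1} This part is classical. Set $L:=\Frac(R^\sigma)$, so that $R^\sigma=L\cap R$. If $L$ has transcendence degree at most two, we apply Zariski's theorem. Otherwise, $\Frac(R)$ is a finite extension of $L$. Then $\sigma$ has finite order, and we apply Noether's theorem.

\eqref{c2} Adjoining variables that are fixed by $\sigma$ replaces $R^\sigma$ with a polynomial ring over it, so we may assume $n=5$. In positive characteristic, the claim is Theorem~\ref{thmmain}. In characteristic zero, let $D$ be the derivation of \cite{DF99} and $\sigma:=\exp(D)$. Then $\sigma-\mathrm{id}$ is the product of $D$ with the invertible operator $\sum_{j\ge0}D^j/(j+1)!$, whence $R^\sigma=\ker D$.
\end{proof}

\end{document}
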